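\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathcal D}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{The tautological ring of $M_{g,n}^{rt}$ for $n\geq 9$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Introduction.}
Let $M_{g,n}^{rt}$ be the moduli space of stable $n$-pointed curves of genus $g$ with rational tails. In genus one it coincides with the compact type space $M_{1,n}^{ct}$, and Tavakol [T1] proved that its tautological ring is Gorenstein. For each $n\geq 9$ we determine the genera to which this theorem extends:
$$\textit{for $n\geq 9$, the ring $R^*(M_{g,n}^{rt})$ is Gorenstein if and only if $g\leq 3$.}$$
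The new part is that the pairing degenerates in every genus $g\geq4$, with a number of markings that does not grow with $g$. More precisely, put
$$n(g)=\begin{cases}9& g=4,6,\\ 8& g\geq5 \text{ odd},\\ 7& g\geq 8\text{ even}.\end{cases}$$
For $n\geq n(g)$, Theorem \ref{main} gives a kernel of dimension at least $\max(1,\lfloor g/4\rfloor-1)$, both in the Chow ring and in cohomology. No computer calculation is used. We do not decide the cases $n<n(g)$.

For compact type, the theorem of [T1] fails when $g\geq2$ and $2g+n\geq12$ [P, CLS]. For rational tails it holds for all $n$ in genus zero [Ke], two [T2] and three [PTY]. Pixton [Pi2] showed by computer that $R^*(M_{25})$ is not Gorenstein, and he reports similar calculations in finitely many other genera. Petersen, Tavakol and Yin [PTY] expected a failure for $(g,n)=(5,8)$, which we confirm.

It is also asserted in [PTY] that the ring is Gorenstein for $g=4$ and all $n$. \emph{Our theorem contradicts this assertion for $n\geq9$.} The reason is that the cube of the Gross--Schoen cycle does not vanish in genus four (Proposition \ref{cube}). This class needs nine markings, so there is no conflict for $n\leq8$. Granting that part of their calculation, the bound $9$ above is optimal. The proof of Theorem \ref{main} does not depend on [PTY].

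After recalling some known facts, we show in the second section that tautological classes just above the middle degree which are not divisible by a cotangent class $\psi$ force the pairing to degenerate. The third section proves that $\kappa_i$ is not divisible by $\psi$ on $M_{2i+1,1}$. This is what keeps the number of markings bounded. In the fourth section we relate cyclic trigonal curves of genus four to lines on the Fermat cubic fourfold. In the last section we attach tails of odd genus to these curves and obtain the theorem. One integral is evaluated in the appendix.

\section{\bf Known facts about the ring $R^*(M_{g,n}^{rt})$}

We work over $\mathbb C$. Chow groups have rational coefficients and cohomology has complex coefficients. Let $g\geq2$, and let $C_g^n$ be the $n$-fold fiber power of the universal curve over $M_g$. Its tautological ring is generated by the diagonals, the relative canonical classes and the $\kappa$ classes. We write $RH^d\subset H^{2d}$ for the span of the image of $R^d$.

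By [D, III, 8.2.8], a class on a smooth projective variety which vanishes off a normal crossings divisor is a sum of push-forwards from the components of the divisor. The class $\lambda_g\lambda_{g-1}$ vanishes on the boundary of $\overline M_g$ [F]. Hence an algebraic cohomology class $\alpha$ on a smooth space which is proper over $M_g$ has a well-defined evaluation
$$\epsilon(\alpha)=\int_{\overline M_g}\overline\alpha\,\lambda_g\lambda_{g-1},$$
where $\overline\alpha$ extends the push-forward of $\alpha$ to $M_g$. The ring $R^*(M_{g,n}^{rt})$ vanishes above degree $g-2+n$, and $\epsilon$ identifies its part of that degree with $\mathbb Q$ [L1, F, GV]. So it is Gorenstein exactly when the pairing $\epsilon(\alpha\beta)$ is perfect.

Denote by $N^d\subset RH^d$ the kernel of this pairing. For $n'\leq n$, the contraction $M_{g,n}^{rt}\to C_g^{n'}$ is projective and surjective. Pull-back along it is therefore injective, and both pull-back and push-forward preserve tautological classes. The projection formula gives
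\begin{equation}\label{red}
\dim N^d(M_{g,n}^{rt})\geq\dim N^d(C_g^{n'}).
\end{equation}

We need two explicit results. The first was conjectured in [F] and proved in [GP, Gi]. There is a constant $\gamma_g\neq0$ such that on $M_{g,n}^{rt}$
\begin{equation}\label{faber}
\epsilon(\psi_1^{k_1}\cdots\psi_n^{k_n})=\gamma_g\,\frac{(2g-3+n)!}{\prod_j(2k_j-1)!!},\qquad \sum k_j=g-2+n,
\end{equation}
if all $k_j>0$. By the string equation this remains true if one $k_j$ is zero, with $(-1)!!=1$.

For the second, consider the classes $\psi$ and $\kappa_k=\pi_*(\psi_2^{k+1})$ on $M_{g,1}$. For a power series $f=\sum f_kT^k$ with $f_0$ invertible, put
$$E(f)=f_0^{1-2g}\exp\Big(-\sum_{k\geq1}\kappa_k\,[T^k]\log(f/f_0)\Big).$$
Here $[T^k]$ extracts a coefficient. We write $\{\ \}_d$ for the part of codimension $d$. Let
$$A=\sum_{k\geq0}\frac{(6k)!}{(3k)!(2k)!}\Big(\frac T{216}\Big)^k,\qquad
B=\sum_{k\geq0}\frac{1+6k}{1-6k}\,\frac{(6k)!}{(3k)!(2k)!}\Big(\frac T{216}\Big)^k.$$
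For $0\leq k\leq 3d-g-1$, put $V_k=A$ if $3d-g-1-k$ is even, and $V_k=B$ otherwise. Then
\begin{equation}\label{fz}
[z^k]\,\{E(A+zB)\,V_k(\psi)\}_d=0\quad\text{in } H^{2d}(M_{g,1}).
\end{equation}
Up to nonzero factors, these are the restrictions to $M_{g,1}$ of the relations of [Pi1] with $\sigma=(1^k)$ and $a_1\in\{0,1\}$. They are proved in [PPZ].

Finally, let $M_g^1\to M_{g,1}$ be the bundle of nonzero tangent vectors at the marking. By the Gysin sequence, a class vanishes on $M_g^1$ if and only if it is divisible by $\psi$. The same holds with local coefficients.

\section{\bf The ring $RH^*(C_g^n)$ and the class $\psi$}

\subsection{Twisted classes}
Let $\pi:\mathcal C\to Y$ be a family of curves of compact type with a section $p$ and relative canonical class $K$. Let $\HH$ be the local system of first homology groups of the fibers. By the Leray sequence there is a unique class $\omega\in H^1(\mathcal C,\HH)$ which is the identity of $H_1$ on each fiber and vanishes along $p$. As in Kawazumi [Ka], put
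$$m_{a,b}=\pi_*(K^a\omega^b)\in H^{2a+b-2}(Y,\HH^{\otimes b}).$$
Products of twisted classes take values in the tensor product of the coefficients, in the order written. The classes $m_{a,b}$ commute with base change.

View $C_g^{s+1}$, for $s\geq1$, as the $s$-fold power of the universal curve over $M_{g,1}$. Define
$$\rho:H^{k+s}(C_g^{s+1})\to H^k(M_{g,1},\HH^{\otimes s}),\qquad \rho(\alpha)=\pi_*(\alpha\,\omega_1\cdots\omega_s),$$
and let $T^k_s$ be the image of the tautological classes. This is a pointed version of the groups in [PTY]. Applying $\rho$ to products of diagonals and canonical classes shows that monomials in the $m_{a,b}$ with $b\geq1$ lie in these groups.

In the other direction, put $\iota(t)=\langle t,\omega_1\cdots\omega_s\rangle$, contracting with the intersection form. Then $\rho\iota=\pm1$ and $\iota\rho=\pm\Pi$, where $\Pi$ is the projector given by the correspondence
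$$\prod_{j=1}^s(\Delta_{jj'}-\Delta_{jp}-\Delta_{j'p}-\psi).$$
It suffices to check this one factor at a time. The cohomology of a family of smooth pointed curves is the direct sum of $H^*(Y)$, $[p]H^*(Y)$ and the image of $\iota$. The last summand is $\ker\pi_*\cap\ker p^*$. Both $\rho$ and $\Pi$ kill the first two summands, and $\Pi$ fixes the third.

The correspondence is symmetric and tautological. So $\iota$ identifies $T^*_s$ with an orthogonal direct summand of $RH^*(C_g^{s+1})$, in which $T^k_s$ is paired with $T^{2g-2-k}_s$.

\subsection{A Lefschetz property}
We use the following consequence of the descent lemma of Cattani, Kaplan and Schmid [CKS, Ca], obtained by applying that lemma $r$ times. Let $\gamma$ be a product of $r$ nef classes on a smooth projective variety of dimension $N+r$, and let $H$ be ample. If $\alpha$ has cohomological degree $k\leq N$ and $H^{N-k}\gamma\alpha=0$, then $\gamma\alpha=0$. For related results on characteristic classes of positive bundles see [RT]. The possibility of a Lefschetz principle for $M_{g,n}^{rt}$ was raised in [P].

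Fix a finite \'etale cover $M'\to M_g$ by a variety with a projective compactification $\overline{M'}$ mapping to the stack $\overline M_g$ [L2].

\begin{lemma}\label{HL}
Let $U\to M'$ be smooth and projective with connected fibers of dimension $e$. Let $\ell$ be an ample $\mathbb Q$-divisor class on $U$, and put $N=g-2+e$. Suppose that $\alpha\in H^k(U)$ is algebraic, $k\leq N$ and $\ell^{N-k}\alpha=0$. Then $\epsilon(\alpha\beta)=0$ for all algebraic classes $\beta$.
\end{lemma}
\begin{proof}
Take a projective compactification $X_0$ of $U$ over $\overline{M'}$, with an ample class $H_0$. For small rational $\delta>0$ the class $\ell-\delta H_0$ is ample on $U$, so a multiple of it defines a map to a projective space. The closure of the graph of this map carries an ample class extending $\ell$. Resolve it by blow-ups outside $U$, and subtract small multiples of the exceptional divisors. We obtain a smooth compactification $X$ over $\overline{M'}$, with simple normal crossings boundary, and an ample class $\overline\ell$ extending $\ell$.

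The boundary of $X$ maps to that of $\overline M_g$, since $U$ is proper over $M'$. Hence an extension $\overline\alpha$ of $\alpha$ satisfies $\overline\ell^{N-k}\overline\alpha\lambda_g\lambda_{g-1}=0$.

Let $q:\mathbb P(\mathbb E)\times_X\mathbb P(\mathbb E)\to X$ be the square of the bundle of quotient lines of the Hodge bundle. Its hyperplane classes $\xi_1,\xi_2$ are nef [Ko], so $H=\overline\ell+\xi_1+\xi_2$ is ample. The space has dimension $N+4g-3$. Put $\gamma=\xi_1^{2g-1}\xi_2^{2g-2}$. Mumford's relation $c(\mathbb E)c(\mathbb E^\vee)=1$ gives
$$q_*(\gamma\,\xi_1^a\xi_2^b)=\lambda_{g+a}\lambda_{g-1+b},$$
which is zero unless $a=b=0$. Thus $\xi_1\gamma=\xi_2\gamma=0$, and a class from $X$ is killed by $\gamma$ exactly when it is killed by $\lambda_g\lambda_{g-1}$. It follows that $H^{N-k}\gamma\overline\alpha=0$. The descent lemma gives $\gamma\overline\alpha=0$, that is, $\overline\alpha\lambda_g\lambda_{g-1}=0$.
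\end{proof}

\begin{prop}\label{crit}
If $g+s=2d$, then $\dim N^d(C_g^{s+1})\geq\dim\,(T^g_s/\psi T^{g-2}_s)$.
\end{prop}
\begin{proof}
We show that any $t\in T^{g-2}_s$ with $\psi t=0$ pairs to zero with $T^g_s$. The rank of the pairing $T^{g-2}_s\times T^g_s\to\mathbb C$ is then at most $\dim\psi T^{g-2}_s$, and the claim follows.

Let $C'$ and $J$ be the universal curve and its Jacobian over $M'$. Let $\theta$ be the symmetric theta class on $J$, trivial along the zero section. As $\lambda_1$ is ample on $M'$, the class $\theta+c\lambda_1$ is ample for large $c$. Multiplication by an integer $l>0$ is finite and $[l]^*\theta=l^2\theta$. Hence $\theta+\delta\lambda_1$ is ample for every rational $\delta>0$.

The finite map $C'\to J$ given by $K-(2g-2)p$ pulls $\theta$ back to
$$-\tfrac12\pi_*\big((K-(2g-2)p)^2\big)=2g(g-1)\psi-6\lambda_1.$$
So $\psi-\delta\lambda_1$ is ample on $C'$ for small $\delta>0$. Consequently $\ell=\psi+\theta_1+\dots+\theta_s$ is ample on $U=C'\times_{M'}J^s$.

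Define $\omega_J\in H^1(J,\HH)$ in the same way as $\omega$, using the zero section, and put
$$\alpha=\langle t,\omega_{J,1}\cdots\omega_{J,s}\rangle\in H^{g-2+s}(U).$$
This class is algebraic. Indeed, it is obtained from $\iota(t)$ by applying the correspondence $\langle\omega,\omega_J\rangle$ in each factor, and up to sign this is the Chern class of the rigidified Poincar\'e bundle.

We have $\theta^g\omega_J=0$, because $[l]^*$ multiplies this class by $l^{2g+1}$, whereas only the eigenvalues $1,l,\dots,l^{2g}$ occur. Together with $\psi t=0$ this gives $\ell^{s(g-1)+1}\alpha=0$. The exponent is $N-k$ for $N=g-1+gs$ and $k=g-2+s$, so Lemma \ref{HL} applies. The product $a$ of the Abel--Jacobi maps satisfies $a^*\alpha=\iota(t)$. Hence, over $M'$, we have $\epsilon(\iota(t)\beta)=\epsilon(\alpha\,a_*\beta)=0$ for all tautological $\beta$.
\end{proof}

\section{\bf The class $\kappa_i$ on $M^1_{2i+1}$}

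Pixton [Pi2, Section 4] asks a question which predicts that $\kappa_i$ is divisible by $\psi$ in genus $2i$. We need to know that this is never so in genus $2i+1$. Fix $i\geq1$ and put
$$h=2i+1,\quad d=i+1,\quad e=2h-1+d=5d-3,$$
$$c(z)=\sum c_kz^k=(1+z)^e\Big(\frac{e+1}{1-z}+\frac2{(1-z)^2}\Big).$$

\begin{lemma}\label{syz}
Let $\Phi$ be a polynomial in the $f_k/f_0$, homogeneous of weight $d$, where $f_k$ has weight $k$. For $f=A+zB$ we have
$[z^d]\,c(z)f_0^{1-2h}\Phi=0.$
\end{lemma}
\begin{proof}
We have $f_0=1+z$, and $G(z)=(1+z)^d\Phi$ is a polynomial of degree at most $d$. Comparing coefficients gives $6T\partial_T(A+B)=B-A$. Since
$$\frac f{f_0}=\frac{A+B}2+\frac{z-1}{z+1}\cdot\frac{B-A}2,$$
we get $\partial_z(f/f_0)=3T\partial_T(f/f_0)$ at $z=1$. By homogeneity $\partial_z\Phi=3d\Phi$ there, so $G'(1)=\frac72d\,G(1)$. The coefficient in question is
$$(e+1)G(1)+2\big((d+1)G(1)-G'(1)\big)=(e+3-5d)\,G(1)=0.\qedhere$$
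\end{proof}

\begin{prop}\label{kappa}
For every $i\geq1$, the class $\kappa_i$ is nonzero in $H^{2i}(M^1_{2i+1})$.
\end{prop}
\begin{proof}
Since $3d-h-1=d$, the relations \eqref{fz} hold on $M_{h,1}$ for $0\leq k\leq d$. Both $A$ and $B$ have constant term $1$, so we may define
$$\beta=\sum_{k=0}^dc_{d-k}\,[z^k]\Big\{E(A+zB)\,\frac{V_k(\psi)-1}{\psi}\Big\}_i\in RH^i(M_{h,1}).$$
Then $\psi\beta=0$: the terms containing $V_k$ vanish by \eqref{fz}, and the remaining terms add up to zero by Lemma \ref{syz}. If $\kappa_i$ were divisible by $\psi$, we would have $\kappa_i\beta=0$.

In the appendix we show that $\epsilon(\kappa_i\beta)$ is a nonzero multiple of
\begin{equation}\label{value}
[z^d]\ c(z)\,\frac{(1+z)(b_1-b_2z)}{(1-z/2)^{2h+1}},\qquad
b_l=\int_{-\pi/3}^{\pi/3}\cos^{2i}\Big(\frac{3t}2\Big)\cos(lt)\,dt.
\end{equation}
Clearly $b_1>0$ and $b_1>b_2$. So the three series
$$(1-z)c(z),\qquad \frac{b_1-b_2z}{1-z},\qquad \frac{1+z}{(1-z/2)^{2h+1}}$$
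have positive coefficients, and \eqref{value} is positive.
\end{proof}

\section{\bf The family $\DD$ of curves of genus four}

For distinct complex numbers $a_1,\dots,a_6$, put $P(x)=\prod(x-a_j)$. Let $S$ be the smooth variety of tuples $(a_1,\dots,a_6,\delta)$ with $\delta^3=\prod P'(a_j)$. Let $\pi:\DD\to S$ be the family of smooth projective curves $y^3=P(x)$. They have genus four. The divisor of $dx/y$ is the sum of the six ramification sections $R_j$, whose normal bundles are trivialized by $y$.

The group $\mu_3$ acts by $y\mapsto\zeta y$. Let $\LL\subset\HH$ be the summand on which $\zeta$ acts by $\zeta$; it has rank four. Let $w\in H^1(\DD,\LL)$ be the $\LL$-component of the class $\omega$ defined by the section $R_1$. By uniqueness $\zeta^*w=\zeta w$. Hence $w$ vanishes along every $R_j$, and
\begin{equation}\label{three}
\pi_*(w^b)=0\quad\text{unless $b$ is a positive multiple of $3$.}
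\end{equation}
Put $\nu=\pi_*(w^3)\in H^1(S,\wedge^3\LL)$. This is a component of the class of the Gross--Schoen cycle.

We detect the cube of $\nu$ by a holomorphic form, in the manner of Mumford [M]. The map $\Psi$ below is of the kind used by Schoen [S] for powers of cyclic covers.

\begin{prop}\label{cube}
The class $\nu^3\in H^3(S,\wedge^3\wedge^3\LL)$ is nonzero.
\end{prop}
\begin{proof}
Let $X\subset\mathbb P^5$ be the cubic $\sum u_j^3=0$, and let $F$ be its variety of lines. The space $H^{3,1}(X)$ is spanned by the residue $\eta$ of the rational form with denominator $(\sum u_j^3)^2$. An element $(\zeta_j)\in\mu_3^6$ multiplies $\eta$ by $\prod\zeta_j$. By Beauville and Donagi [BD], $F$ is a smooth projective fourfold, and the universal line sends $\eta$ to the class of an everywhere nondegenerate holomorphic $2$-form $\sigma$.

\emph{Step 1: $\nu$ determines $\sigma$.} Let $\Gamma\subset\mu_3^6$ be the subgroup $\prod\zeta_j=1$. In the coordinates $z_j=u_j^3$ and $t=\prod u_j$, the quotient $X/\Gamma\subset\mathbb P(1^6,2)$ has equations $\sum z_j=0$ and $t^3=\prod z_j$. The class $\eta$ descends to it. Define $\Psi:\DD^4\to X/\Gamma$ on the fiber power by
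$$z_j=\frac{\prod_{k=1}^4(x_k-a_j)}{P'(a_j)},\qquad t=\frac{y_1y_2y_3y_4}{\delta}.$$
The equation $\sum z_j=0$ follows from Lagrange interpolation. At most four of the $z_j$ vanish, and the formulas extend over $x_k=\infty$ by homogeneity. So $\Psi$ is a morphism.

Each factor of $\mu_3^4$ multiplies $\Psi^*\eta$ by $\zeta$. In the cohomology of the fibers of $\DD^4$ this character occurs only in $(\LL^\vee)^{\otimes4}$, in degree four. By the Leray spectral sequence, $\Psi^*\eta=\langle\tau,w_1w_2w_3w_4\rangle$ for a flat section $\tau$ of $(\LL^\vee)^{\otimes4}$. Restrict to the locus where the first three points coincide, and integrate over this triple point. The result is the class
$$\Omega=\langle\tau,\nu w\rangle\in H^2(\DD).$$

Over the points $(x',y')$ of $\DD$ with $y'\neq0,\infty$, define an \'etale $\Gamma$-cover $\widetilde\DD$ by
$$r_j^3=\frac{x'-a_j}{P'(a_j)},\qquad\prod r_j=\frac{y'}\delta.$$
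The formula $u_j=r_j(x-a_j)$ parametrizes a line in $X$, and so gives a map $\ell:\widetilde\DD\to F$. The image of this point $(u_j)$ in $X/\Gamma$ is the value of $\Psi$ at the triple point $(x,y)$ and the point $(x',y')$. Since $x$ has degree three on the curve, the pull-back of $\Omega$ to $\widetilde\DD$ is $3[\ell^*\sigma]$.

\emph{Step 2: a bound on the rank.} Fix $o\in S$. Contract $\ell^*\sigma$ with lifts of vectors in $T_oS$, and restrict to the fiber over $o$. This gives a space $W_o$ of $1$-forms, independent of the lifts.

Suppose that $\nu^3=0$. By Step 1 the form $\ell_1^*\sigma\wedge\ell_2^*\sigma\wedge\ell_3^*\sigma$ on the fiber power $\widetilde\DD^3$ has zero cohomology class. It extends holomorphically to a smooth compactification, so it vanishes identically [D, II, 3.2.13]. Evaluate it on lifts of three vectors of $T_oS$ and on one vertical vector in each factor. Up to sign, the value is the determinant formed by evaluating three elements of $W_o$ on these vertical vectors. Hence $\dim W_o\leq2$.

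\emph{Step 3: symmetry.} The form $\ell^*\sigma$ is $\Gamma$-invariant. Taking its trace from a smooth compactification, we see that it descends to a holomorphic form on all of $\DD$, which $\mu_3$ multiplies by $\zeta$. Therefore
$$W_o\subset\{q(x)\,dx/y^2:\ \deg q\leq2\}.$$
Choose $o$ so that the $a_j$ are the vertices of a regular octahedron in $\mathbb P^1$. A rotation of the octahedron, followed by a renumbering of the $a_j$, lifts to an automorphism of $\DD$ over the analytic germ $(S,o)$. The point $(z_1:\dots:z_6)$ does not change when one M\"obius transformation is applied to all $x_k$ and $a_j$. So this automorphism changes our lines only by permuting the $u_j$ and multiplying them by cube roots of unity. It therefore rescales $\ell^*\sigma$ and preserves $W_o$. The octahedral group acts irreducibly on binary quadratic forms, so Step 2 forces $W_o=0$.

\emph{Step 4: contradiction.} The equality $W_o=0$ says that, for a vertical vector $v$ over $o$, the vector $d\ell(v)$ is $\sigma$-orthogonal to the image of $d\ell$.

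The map $d\ell$ is surjective. Indeed, nearby lines in $X$ can be written as $u_j=r_j(x-a_j)$, with $r_j$ and $a_j$ depending holomorphically on the line. The conditions $\sum r_j^3a_j^k=0$ for $0\leq k\leq3$ say that $r_j^3P'(a_j)$ is an affine linear function of $a_j$. After rescaling the $r_j$ we obtain a local section of $\ell$ through any given point.

Moreover $d\ell(\partial/\partial x')\neq0$, because $\partial\log r_j/\partial x'=1/(3(x'-a_j))$ depends on $j$. This contradicts the nondegeneracy of $\sigma$.
\end{proof}

\section{\bf The tautological ring $R^*(M_{g,n}^{rt})$}

By Proposition \ref{crit}, we need elements of $T^g_s$ which remain independent on $M_g^1$. We test them on families of nodal curves. This is the familiar method of restricting to subsurfaces; compare [CF].

\begin{lemma}\label{plumb}
Let $\phi:Y\to M_{g,1}^{ct}$ be a family obtained by gluing families of smooth curves along sections. Assume that the tangent lines at the marking and at all branches of the nodes are trivialized. If a polynomial in the $m_{a,b}$ vanishes on $M_g^1$, then it vanishes on $Y$.
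\end{lemma}
\begin{proof}
The map $\phi$ lifts to the bundle of nonzero tangent vectors over $M_{g,1}^{ct}$, on which the $m_{a,b}$ are defined. Its image lies in one boundary stratum. The normal bundle of this stratum pulls back to a sum of trivialized lines, one for each node. Moving in the direction $(1,\dots,1)$ in a tubular neighborhood gives a homotopy to a map into $M_g^1$.
\end{proof}

\begin{lemma}\label{step}
Suppose that some monomials in the $m_{a,b}$ with $b\geq1$ are linearly independent in $H^g(M_g^1,\HH^{\otimes s})$. Then the same monomials, multiplied by $m_{1,1}$, are linearly independent in $H^{g+1}(M_{g+1}^1,\HH^{\otimes(s+1)})$.
\end{lemma}
\begin{proof}
Fix an elliptic curve $(C;O)$ and take $Y=M_g^1\times(C-O)$. Glue the marking $p$ to $O$, and mark the moving point of $C$. Project the first $s$ coefficient factors to the homology of the genus $g$ component, and the last one to $H_1(C)$.

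The genus $g$ part of $\omega$ vanishes on $C$. On the other component $K$ becomes $K+[p]$, and $[p]\omega=0$. So each monomial restricts to the same monomial in genus $g$. The last factor restricts to $-2g$ times the identity in $H^1(C-O)\otimes H_1(C)$. Now apply the K\"unneth formula and Lemma \ref{plumb}.
\end{proof}

\subsection{Attaching tails to $\DD$}
Let $r\in\{0,1,2\}$, and let $I=(i_1<\dots<i_r)$ be a sequence of non-negative integers. Put $h_j=2i_j+1$ and $g=4+\sum h_j$, and consider
$$\alpha_I=m_{1,1}^2\cdot\prod_{j=1}^rm_{i_j+1,2}\cdot m_{0,3}^{2-r}\in T^g_{8-r}.$$
Let $U_r\subset\DD^{r+1}$ be the set of tuples $(p_0,\dots,p_r)$ whose $x$-coordinates differ from each other and from the $a_j$. Over
$$Y_I=U_r\times\prod_{j=1}^rM^1_{h_j}$$
attach the curve of genus $h_j$ at $p_j$, and mark $p_0$. The form $dx/y$ trivializes the tangent lines at the $p_j$, so Lemma \ref{plumb} applies.

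Let $w_j$ be the pull-back of $w$ along $p_j$, and put $v_j=w_j-w_0$. Project the coefficients to $\LL$. Then $\omega$ becomes $w-w_0$ on the genus four component and $v_j$ on the $j$-th tail. On the genus four component $K=\sum[R_k]+\sum_{j\geq1}[p_j]$. This is a sum of disjoint sections with trivial normal bundles, so $K^2=0$ there. On the $j$-th tail $K$ has degree $2h_j-1$. Using \eqref{three} we find
\begin{equation}\label{pull}
m_{0,3}\mapsto\nu,\qquad m_{1,b}\mapsto6(-w_0)^b+\sum_j2h_jv_j^b,\qquad m_{a+1,b}\mapsto\sum_j\kappa_a^{(j)}v_j^b\quad(a\geq1),
\end{equation}
where $\kappa_a^{(j)}$ comes from $M^1_{h_j}$.

Take the K\"unneth component of $\alpha_I$ which has degree $2i_j$ on each $M^1_{h_j}$. By \eqref{pull} it is
\begin{equation}\label{kun}
Q_0\cdots Q_r\,\nu^{2-r}\cdot\prod_{i_j>0}\kappa^{(j)}_{i_j}.
\end{equation}
Here $Q_0=(-6w_0+\sum2h_jv_j)^2$, and $Q_j=v_j^2$ if $i_j>0$. If $i_1=0$, then $Q_1=6w_0^2+\sum2h_jv_j^2$.

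\begin{prop}\label{nonzero}
The class \eqref{kun} is nonzero on $Y_I$. In particular, $\alpha_I$ is nonzero on $M_g^1$.
\end{prop}
\begin{proof}
By Proposition \ref{kappa} it suffices to show that $\gamma=Q_0\cdots Q_r\nu^{2-r}$ is nonzero on $U_r$. Note that $\gamma$ is defined on all of $\DD^{r+1}$.

Let $\mathbf w$ be the image of $w_0\cdots w_r$ in $H^{r+1}(\DD^{r+1},\Sym^{r+1}\LL)$. The group $\Sigma=\mu_3^{r+1}\rtimes S_{r+1}$ acts on $\mathbf w$ through the character $\chi=\mathrm{sgn}\cdot\prod\zeta_j$. Every point of $Z=\DD^{r+1}-U_r$ is fixed by an element on which $\chi\neq1$: either an element of one factor $\mu_3$, or a transposition composed with $(\zeta,\zeta^{-1})$. So the $\chi$-part of the direct image of the coefficients on $Z/\Sigma$ is zero, and $\mathbf w$ restricts to zero on $Z$. If $\gamma$ vanished on $U_r$, we would therefore have $\gamma\mathbf w=0$ on $\DD^{r+1}$. We show that the push-forward of $\gamma\mathbf w$ to $S$ is nonzero.

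For a word $u$ of length $2r+2$ in the $w_k$, put $\Lambda(u)=\pi_*(u\,\nu^{2-r}\mathbf w)$. By \eqref{three} this is zero unless each $w_k$ occurs exactly twice. In that case it is obtained from $\pm\nu^3$ by permuting the tensor factors and symmetrizing the last $r+1$ of them. Thus $\pi_*(\gamma\mathbf w)=\varphi(\nu^3)$ for a $GL(L)$-equivariant map
$$\varphi:\wedge^3\wedge^3L\to L^{\otimes(8-r)}\otimes\Sym^{r+1}L,\qquad L=\mathbb C^4.$$
The source is irreducible, since $\wedge^3L\cong L^\vee\otimes\det L$. So $\varphi$ is either zero or split injective. By Proposition \ref{cube} it remains to see that $\varphi\neq0$.

Write $Q_j=\sum q_j^{kl}w_kw_l$ with $q_j^{kl}=q_j^{lk}$, and put $M_{kl}=w_kw_l+w_lw_k$. The map $\Lambda$ is alternating under permutations of the $w_k$. In particular it kills the products containing the same $M_{kl}$ twice. Hence
$$\Lambda(Q_0\cdots Q_r)=D\,\Lambda(w_0^2\cdots w_r^2)+D'\,\Lambda(M_{12}M_{02}M_{01}),$$
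where $D=\det(q_j^{kk})$. The second term occurs only for $r=2$, and $D'$ is the determinant with rows $(q_j^{12},q_j^{02},q_j^{01})$. The values are as follows:
$$\begin{array}{l|l|l}
&D&D'\\\hline
r=0&36&0\\
r=1,\ i_1=0&96&0\\
r=1,\ i_1>0&36+24h_1&0\\
r=2,\ i_1=0&96+64h_2&-8h_2\\
r=2,\ i_1>0&36+24(h_1+h_2)+8h_1h_2&-4h_1h_2
\end{array}$$

Let $e_1,\dots,e_4$ be a basis of $L$, and write $e_{abc}=e_a\wedge e_b\wedge e_c$. We compute the coefficient in $\varphi(e_{123}\wedge e_{124}\wedge e_{134})$ of the following tensor. Place the pairs $e_2\otimes e_3$, $e_2\otimes e_4$, $e_3\otimes e_4$, in this order, in the positions of $Q_0,\dots,Q_r$. Place the unused pairs, each followed by $e_1$, in the positions of the factors $\nu$. Put $e_1^{r+1}$ in the last position.

The word $w_0^2\cdots w_r^2$ contributes $\pm1$. Of the eight words in $M_{12}M_{02}M_{01}$, four assign the same basis vector twice to some $w_k$ and contribute zero. The other four contribute $\pm1$ each. So the coefficient is $\pm D+cD'$ with $c$ even and $|c|\leq4$. In the first four rows of the table $D>4|D'|$. In the last row the coefficient is congruent to $4$ modulo $8$. Hence $\varphi\neq0$.
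\end{proof}

\subsection{The kernel of the pairing}

\begin{thm}\label{main}
Let $g\geq4$ and $n\geq n(g)$, and put $d=(g+n(g)-1)/2$. The classes in $R^d(M_{g,n}^{rt})$ which pair to zero with $R^{g-2+n-d}(M_{g,n}^{rt})$ span a subspace of $H^{2d}(M_{g,n}^{rt})$ of dimension at least
$$\max(1,\lfloor g/4\rfloor-1).$$
In particular, neither $R^*(M_{g,n}^{rt})$ nor $RH^*(M_{g,n}^{rt})$ is Gorenstein.
\end{thm}
\begin{proof}
The pairing is defined over $\mathbb Q$ and factors through cohomology, so the subspace in question is $N^d(M_{g,n}^{rt})$. By \eqref{red} and Proposition \ref{crit}, it suffices to find the stated number of elements of $T^g_{n(g)-1}$ which are independent on $M_g^1$.

For $g=4,5,7$, apply Proposition \ref{nonzero} with $I=\emptyset$, $(0)$, $(1)$ respectively.

For even $g\geq8$ there are $\lfloor g/4\rfloor-1$ pairs $I=(i_1<i_2)$ with $i_1+i_2=(g-6)/2$. Suppose that a linear combination of the classes $\alpha_I\in T^g_6$ vanishes on $M_g^1$. If $i_1>0$, then \eqref{pull} shows that only $\alpha_I$ contributes to the K\"unneth component of bidegree $(2i_1,2i_2)$ on $Y_I$. So the coefficient of $\alpha_I$ is zero by Proposition \ref{nonzero}. Only the pair with $i_1=0$ remains, and its coefficient is zero by the same proposition.

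The case $g=6$ and the cases of odd $g\geq9$ follow from genus $g-1$ by Lemma \ref{step}.
\end{proof}

Together with the results of [Ke], [T1], [T2] and [PTY] in genus $0,1,2$ and $3$, this gives:

\begin{cor}
Let $n\geq9$. The ring $R^*(M_{g,n}^{rt})$ is Gorenstein if and only if $g\leq3$.
\end{cor}

\section{\bf Appendix: Derivation of the formula \eqref{value}}

We keep the notation of the third section. The sign $\doteq$ denotes equality up to a nonzero factor depending only on $i$. For $v=\sum_{k\geq-1}v_kT^k$, put
$$\widehat v=\sum v_k\frac{x^{2k+1}}{(2k+1)!!}.$$
If $v$ is a power series, then $d\widehat v=\widehat{v/T}\;x\,dx$.

For $f_0=1$, the usual formula for push-forwards of $\psi$ classes reads
$$E(f)\,\psi^a=\sum_{l\geq0}\frac1{l!}\,\pi_*\Big(\psi_1^a\prod_{j=2}^{l+1}\psi_j\big(1-f(\psi_j)\big)\Big).$$
By \eqref{faber}, the evaluation of this class on $M_{h,1}$ is
$$\frac{\gamma_h}{(2a-1)!!}\,[x^{2(h-1-a)}]\sum_{l\geq0}\frac{(2h-2+l)!}{l!}\Big(1-\frac{\widehat f}x\Big)^l.$$
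Summing the binomial series, we get for every power series $v$
$$\epsilon\big(E(f)v(\psi)\big)\doteq\Res_{x=0}\widehat f^{\,1-2h}\,d\widehat v.$$
By homogeneity this holds for any invertible $f_0$. Replace $f$ by $(1-tT^i)f$ and differentiate at $t=0$. The result is
$$\epsilon\big(\kappa_iE(f)v(\psi)\big)\doteq\Res_{x=0}W\,d\widehat v,\qquad W=\widehat{T^if}\cdot\widehat f^{\,-2h}.$$

Now take $f=A+zB$ and write $W=\sum W_kz^k$. The residue of $W\,d(1/x)$ has the form $f_0^{1-2h}\Phi$ with $\Phi$ of weight $h-i=d$. By Lemma \ref{syz} we may therefore replace $(V_k-1)/T$ by $V_k/T$ when evaluating $\kappa_i\beta$. Integration by parts gives
\begin{equation}\label{sum}
\epsilon(\kappa_i\beta)\doteq\sum_{k=0}^dc_{d-k}\Res_{x=0}\phi_k,\qquad\phi_k=\widehat{V_k/T}\;dW_k.
\end{equation}

We have $\widehat A=x\,{}_2F_1(\frac16,\frac56;\frac32;x^2)$ and $\widehat B=x\,{}_2F_1(-\frac16,\frac76;\frac32;x^2)$. Substitute $x=\sin\frac{3\vartheta}2$, so that $x\,dx=\frac34\sin3\vartheta\,d\vartheta$. The classical identity $\sin at=a\sin t\;{}_2F_1(\frac{1-a}2,\frac{1+a}2;\frac32;\sin^2t)$ gives
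$$\widehat A=\tfrac32\sin\vartheta,\qquad\widehat B=\tfrac34\sin2\vartheta,\qquad
\widehat{A/T}=\frac{2\cos\vartheta}{\sin3\vartheta},\qquad\widehat{B/T}=\frac{2\cos2\vartheta}{\sin3\vartheta}.$$
By induction on $j$, the function $\widehat{T^jA}$ is a combination of the $\sin l\vartheta$ with $3\nmid l$, $0<l\leq3j+1$ and $l\equiv j+1\pmod2$. The same holds for $\widehat{T^jB}$, with $l\leq3j+2$ and $l\equiv j\pmod 2$. Since $\widehat f=\frac32\sin\vartheta\,(1+z\cos\vartheta)$, the functions $W_k$ with $k\leq d$ have the following properties:
\begin{itemize}
\item $W_k$ is odd and has poles only at multiples of $\pi$;
\item $W_k(\vartheta+\pi)=(-1)^{d-k}W_k(\vartheta)$;
\item $W_k$ and $W_k'$ are bounded as $|\mathrm{Im}\,\vartheta|\to\infty$, because $3i+1+k-2h=k-d\leq0$.
\end{itemize}
Recall that $V_k=A$ exactly when $d-k$ is even. So $\phi_k$ is invariant under $\vartheta\mapsto-\vartheta$ and $\vartheta\mapsto\vartheta+\pi$, and it tends to zero as $|\mathrm{Im}\,\vartheta|\to\infty$. Its residues at $0$, $\pi/3$ and $2\pi/3$ add up to zero, and the last two are equal. As $\cos\vartheta=\cos2\vartheta=-\frac12$ at $2\pi/3$, we find for both parities of $k$ that
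$$\Res_{0}\phi_k=\tfrac23\,W_k'(2\pi/3).$$
Thus \eqref{sum} becomes $\epsilon(\kappa_i\beta)\doteq[z^d]\,c(z)\,W'(2\pi/3)$.

At $\vartheta=2\pi/3$ we have $x=0$. The derivative of $\widehat{T^if}$ vanishes there, because $i\geq1$. At the same point $\widehat f\doteq1-z/2$ and $d\widehat f/d\vartheta\doteq1+z$. Hence
$$W'(2\pi/3)\doteq\widehat{T^if}(2\pi/3)\cdot\frac{1+z}{(1-z/2)^{2h+1}}.$$
Finally, the formula for repeated integration gives
$$\widehat{T^if}(2\pi/3)=\frac1{i!}\int_0^{2\pi/3}\Big(-\frac{x^2}2\Big)^id\widehat f\ \doteq\int_0^{2\pi/3}\sin^{2i}\Big(\frac{3\vartheta}2\Big)(\cos\vartheta+z\cos2\vartheta)\,d\vartheta.$$
Put $\vartheta=\pi/3+t$ and discard the odd part of the integrand. The last integral becomes $\frac12(b_1-b_2z)$, which proves \eqref{value}.

\end{document}
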